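\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Roman{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}[lemma]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sG}{\mathsf G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\capa}{\operatorname{Cap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} [#2.]\\}

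\title{Langer's nucleation formula for interacting Brownian particles\\ in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Brownian particles on a $d$-dimensional torus of side $L$, at density $\rho N$ and fixed temperature, which attract each other through a potential of range one and strength $1/N$. For $\rho<1$ the homogeneous gas is metastable. We prove that the first nucleation time is asymptotically exponential as $N\to\infty$, and we determine its rate up to a factor $1+o(1)$ whenever $L^d\ge N$ and $\log L=o(N)$. For $L^d\gg N$ the rate is proportional to the volume and is given by Langer's formula for conservative dynamics, with a renormalised Fredholm determinant. The result requires the critical cluster to be unique and non-degenerate, which we prove in every dimension for small $\rho$.

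In the last chapter we show that, in polynomial volumes, the same law holds for every deterministic initial configuration that is close to homogeneous.
\end{abstract}

\section*{Introduction}

A supersaturated vapour survives until a fluctuation assembles a cluster that is large enough to keep growing. Nucleation theory predicts that such clusters appear at a constant rate per unit volume. Langer \cite{Langer} gave a formula for this rate, which is the Eyring--Kramers formula of a spatially extended system. In a gas the cluster has to collect its particles from the surroundings, so the relevant version of the formula is the one for conservative dynamics; see \cite{LT,Lutsko} for physical derivations.

In this paper we prove that formula for the system
\begin{equation}\label{SDE}
dX_i=\frac1N\sum_{j=1}^n\nabla J(X_i-X_j)\,dt+\sqrt2\,dB_i,\qquad 1\le i\le n=\rho NL^d,
\end{equation}
on the torus $\T=\R^d/L\mathbb Z^d$. The kernel $J\ge0$ has range one, so each particle interacts with order $N$ others. The temperature is fixed, and both $N$ and $L$ tend to infinity. We obtain two results.
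\begin{itemize}
\item In Chapter \ref{ChMain} we start from the Gibbs measure restricted to the vapour phase. We show that the nucleation time is asymptotically exponential and compute its rate, prefactor included, in all subexponential volumes with $L^d\ge N$.
\item In Chapter \ref{ChDet} we show that in polynomial volumes the same holds for deterministic initial configurations, and for independent uniformly distributed particles.
\end{itemize}

We now describe earlier work. Tunnelling of mean-field diffusions was announced by Dawson and G\"artner \cite{DG}. Bashiri and Menz \cite{BM} proved Kramers' law for a mean-field model with a scalar order parameter, in a joint limit of many particles and low temperature. At fixed temperature they determined the transition time up to a constant factor. They asked for the prefactor in that regime, with the empirical measure as the order parameter, and for a way to dispense with the last-exit initial distribution. These questions are our starting point. For \eqref{SDE} on a torus of fixed size, Gvalani and Schlichting \cite{GS} constructed the mountain pass, and Banerjee \cite{Ban} found the exponential order of the transition times on the circle. Monmarch\'e \cite{Mon} proved approximate exponentiality of exit times for quadratic interactions. Prefactors for stochastic partial differential equations with small noise are obtained in \cite{BDW,BD}.

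Less is known in growing volumes. Penrose and Lebowitz \cite{PL} introduced the restricted ensemble for Kac potentials and bounded the rate of escape from it. Schonmann and Shlosman \cite{SS} found the exponential order of the lifetime for the two-dimensional Glauber dynamics in a small field. For conservative dynamics, the closest result is that of Bovier, den Hollander and Spitoni \cite{BHS}, who obtained a prefactor for the Kawasaki dynamics as the temperature tends to zero. We know of no earlier proof of the prefactor for a conservative dynamics at fixed temperature in a volume that tends to infinity.

The large volume creates three difficulties. The vapour relaxes only on the diffusive time scale $L^2$, so there is no uniform spectral gap, either in the metastable state or transversally to the saddle. The entropy of the thermal fluctuations is extensive and exceeds the barrier, so the usual large deviation estimates give no information. Finally, the dynamics has no comparison principle.

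We use the potential-theoretic approach \cite{BEGK,BdH}, together with a Gaussian (Hubbard--Stratonovich) representation of the Gibbs measure. A transport inequality of Bobkov and Ledoux \cite{BL} gives estimates from which the extensive entropy cancels. To control the equilibrium potential away from the saddle, we compare \eqref{SDE} with the chain that resamples the Gaussian field and the particles in turn (the proximal sampler of \cite{LST}). This chain relaxes in a bounded number of steps, and the comparison costs only a factor $L^2$. Our Poincar\'e inequality in the vapour follows the two-scale arguments of \cite{GORV,BB}. The passage from capacities to the exponential law is a variant of the soft capacities of \cite{BG}.

The scope of the results is limited in three ways. We verify the non-degeneracy hypothesis only for small $\rho$. We do not treat exponentially large volumes. The interaction is purely attractive, and we follow the system only until a cluster of any prescribed size has formed.

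\paragraph{Outline of the paper.}
Chapter \ref{ChModel} contains the model and the results. Chapters \ref{ChMain} and \ref{ChDet} prove Theorems \ref{ThmI} and \ref{ThmII}. The appendix contains the equilibrium estimates and the analysis of the dilute regime.

\paragraph{Notation.}
\begin{itemize}
\item $c,C>0$ are constants that do not depend on $N$ and $L$, and $o(1)$ refers to $N\to\infty$. An event has \emph{overwhelming probability} if its complement has probability $O(L^{-k})$ for every $k$.
\item $\ip\varphi m=\int\varphi\,dm$, $Jm=J*m$ and $\Av g=L^{-d}\int_\T g$. Rapidly decaying functions on $\R^d$ are regarded as functions on $\T$ by periodisation.
\item For a signed measure $m$ on $\T$ and $z\in\T$, let
\[
\|m\|_z=\sup\{|\ip\varphi m|:\ \varphi\text{ smooth},\ |\partial^\alpha\varphi|\le e^{-c_0|\cdot-z|}\text{ for }|\alpha|\le d\}.
\]
Here $c_0>0$ is a small constant, fixed in Section \ref{SecLand}.
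\end{itemize}

\section{The model and the results}\label{ChModel}

\subsection{The microscopic model}

Let $d\ge1$. The kernel $J$ is smooth, even, non-negative and supported in the unit ball, with $\int J=1$ and $\hat J\ge0$. We fix $\rho\in(0,1)$. Any other fixed temperature reduces to \eqref{SDE} by rescaling $N$, $\rho$ and time. Throughout, $L=L_N$ is such that $n$ is an integer and
\begin{equation}\label{regime}
L^d\ge N,\qquad \log L=o(N).
\end{equation}
The process is reversible with respect to
\[
\mu(dx)\propto e^{H(x)}dx,\qquad H(x)=\frac1{2N}\sum_{i,j}J(x_i-x_j),
\]
and its Dirichlet form is $\cE(f)=\int|\nabla f|^2d\mu$. For $x\in\T^n$ put
\[
\varrho^x=\frac1N\sum_i\delta_{x_i},\qquad u^x=J\varrho^x-\rho,\qquad \fm(x)=\int_\T(J\varrho^x-1)_+ .
\]
The value $1$ is the spinodal density, so $\fm$ measures the amount of condensed matter. The \emph{vapour phase} and the \emph{nucleation time} are
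\[
\cV=\{\fm=0\},\qquad \tau_R=\inf\{t\ge0:\fm(X(t))\ge R\}.
\]
We shall use the following fact repeatedly:
\begin{equation}\label{bounded}
\varrho\ge0,\quad \int(J\varrho-1)_+\le R\quad\Longrightarrow\quad \varrho\text{ has mass at most $C_R$ in every unit ball.}
\end{equation}
Indeed, these masses are at most $C\sup J\varrho$. The same bound then holds for $|\nabla J\varrho|$, so $J\varrho$ exceeds half its supremum on a ball of fixed radius.

\subsection{The macroscopic energy landscape}

The macroscopic equation is $\partial_t\varrho=\Delta\varrho-\nabla\cdot(\varrho\nabla J\varrho)$ on $\R^d$. Put
\[
G(s)=\rho(e^s-1),\qquad W(s)=\rho(e^s-1-s).
\]
The profile $\rho e^u$ is stationary if $u=JG(u)$. Let $\cH=J^{1/2}L^2(\R^d)$, with the norm $\|J^{1/2}\phi\|=\|\phi\|_2$. The equation $u=JG(u)$ characterises the critical points of
\[
S(v)=\tfrac12\|v\|^2-\int W(v),\qquad v\in\cH.
\]
A \emph{critical cluster} $u_*$ is a non-zero critical point at which $S$ is least. We write
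\[
S_*=S(u_*),\qquad \varrho_*=\rho e^{u_*},\qquad m_*=\varrho_*-\rho,\qquad M_*=\int m_*,\qquad \sA=J^{1/2}\varrho_*J^{1/2}.
\]
The operator $1-\sA$ on $L^2(\R^d)$ represents the Hessian of $S$ at $u_*$. The translations produce $d$ elements of its kernel.

\begin{assumption}\label{Ass}
The critical cluster is unique up to translation, and $\dim\ker(1-\sA)=d$.
\end{assumption}

\begin{proposition}\label{PropCluster}
(i) Critical clusters exist and $S_*>0$. They are non-negative and decay exponentially together with all their derivatives. The operator $1-\sA$ has exactly one negative eigenvalue.

(ii) There is $\rho_0=\rho_0(J,d)>0$ such that Assumption \ref{Ass} holds for all $\rho<\rho_0$.
\end{proposition}

\subsection{Langer's formula}

Let $\Pi$ be the orthogonal projection onto $\ker(1-\sA)$, and define
\[
\sG_{ij}=\int\varrho_*\,\partial_iu_*\,\partial_ju_*,\qquad c_\rho=\int_{\R^d}\frac{\hat J}{1-\rho\hat J}\frac{dk}{(2\pi)^d},
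\]
\[
\mathcal D=e^{M_*c_\rho}\,\big|\det\big[(1-\sA+\Pi)(1-\rho J)^{-1}\big]\big| .
\]
This is a Fredholm determinant, because $\sA-\rho J\ge0$ has trace $J(0)M_*$. The exponential factor is the trace correction familiar from Carleman--Fredholm determinants (compare \cite{BDW}). It appears here because the density, rather than the chemical potential, is prescribed.

The dynamics enters only through the growth rate of the macroscopic equation linearised at $\varrho_*$, which is
\begin{equation}\label{lambda}
\lambda=\sup\Big\{\ip m{Jm}-\int\frac{m^2}{\varrho_*}:\ m\in L^2,\ \|m\|_{-1}=1\Big\}.
\end{equation}
Here $\|m\|_{-1}=\sup\{\ip\varphi m:\varphi\in C_c^\infty,\ \int\varrho_*|\nabla\varphi|^2\le1\}$. We shall see that $0<\lambda<\infty$. Set
\begin{equation}\label{rate}
I_N=\frac\lambda{2\pi}\Big(\frac N{2\pi}\Big)^{d/2}\sqrt{\frac{\det\sG}{\mathcal D}}\;e^{-NS_*},\qquad
k_N=L^dI_N\exp\Big(-\frac{(1-\rho)M_*^2}{2\rho}\frac N{L^d}\Big).
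\end{equation}
Finally, let $\eta_N=(\log L/N)^{1/3}$, $A=\{\|u^x\|_\infty\le4\eta_N\}$ and $B=\{\fm\ge R\}$.

\begin{theorem}\label{ThmI}
Suppose Assumption \ref{Ass} and \eqref{regime}. There is $R_0$ such that the following holds for every fixed $R\ge R_0$.

(i) If $X(0)$ has law $\mu(\,\cdot\,|\,\cV)$, then $k_N\tau_R$ converges in law to an exponential variable of mean one.

(ii) $\capa(A,B)=(1+o(1))k_N\,\mu(\cV)$. Under the last-exit biased distribution on $A$, the mean of $\tau_R$ is $(1+o(1))/k_N$.
\end{theorem}

The last factor in $k_N$ accounts for the depletion of the vapour by the cluster. It tends to one exactly when $L^d\gg N$, and $I_N$ is then the nucleation rate per unit volume.

\subsection{Deterministic initial conditions}

\begin{theorem}\label{ThmII}
Suppose Assumption \ref{Ass}, $R\ge R_0$ and $N\le L^d\le N^K$ for some fixed $K$. Let $X(0)=x$ be any sequence of configurations with
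\[
\sup_z\|\varrho^x-\rho\|_z\le(\log N)^{-2}.
\]
Then $k_N\tau_R$ converges in law to an exponential variable of mean one. The same holds if the particles are initially independent and uniformly distributed.
\end{theorem}

\section{Langer's formula in large volumes}\label{ChMain}

We fix $0<\delta<1-\rho<s_1<\log(1/\rho)$ and put $\theta=\rho e^{s_1}<1$.

\subsection{Preliminaries}

\subsubsection{Analysis of the energy landscape}\label{SecLand}

Let $\cH_L$ be the analogue of $\cH=\cH_\infty$ on $\T$. In both spaces,
\[
\ip{Ja}v_\cH=\ip av,\qquad \|v\|_2\le\|v\|,\qquad \|\partial^\alpha v\|_\infty\le C_\alpha\|v\|.
\]
We also use the equivalent norm
\[
\|v\|_*^2=\|v\|^2-\rho\|v\|_2^2=\sup_a\big(2\ip av-\ip a{J(1-\rho J)^{-1}a}\big).
\]
Suppose that $L_k\to\infty$, that $v_k\in\cH_{L_k}$, and that $v_k(\cdot+z_k^j)\to v^j$ locally uniformly, where the centres $z^j_k$ drift apart. Testing with sums of compactly supported functions $a$ gives
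\begin{equation}\label{lsc}
\sum_j\|v^j\|_*^2\le\liminf_k\|v_k\|_*^2 .
\end{equation}

We use Nehari's method. Let $V(s)=W(s)-\rho s^2/2$ for $s\ge0$ and $V(s)=0$ for $s<0$. Put $\omega(s)=sV'(s)/2-V(s)$ and
\[
S_+(v)=\tfrac12\|v\|_*^2-\int V(v),\qquad \cN(v)=\|v\|_*^2-\int vV'(v),\qquad \Omega(v)=\int\omega(v).
\]
The function $\omega$ is strictly increasing on $[0,\infty)$ and cubic at zero, and $sV'(s)\ge3V(s)$. Hence
\begin{equation}\label{rel}
S\ge S_+=\Omega+\tfrac12\cN,\qquad \|v\|_*^2\le\min\{\cN+6\Omega,\ 2S+4\Omega\},\qquad S_+\ge\tfrac16\|v\|_*^2+\tfrac13\cN .
\end{equation}
Since $W''\le\theta$ on $(-\infty,s_1]$, we also have
\begin{equation}\label{coer}
S(v)\ge\tfrac12(1-\theta)\|v\|^2-C'\qquad\text{if }v\le C\text{ and }\int(v-s_1)_+\le C .
\end{equation}
For the moment, define
\[
S_*=\inf\{\Omega(v):v\in\cH\setminus\{0\},\ \cN(v)\le0\}.
\]
The constraint forces $\|v\|\ge c$, so $S_*>0$ by \eqref{rel}. The next lemma is an instance of concentration-compactness \cite{Lions}. Its proof shows that the two definitions of $S_*$ agree.

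\begin{lemma}\label{LemComp}
Let $L_k\to\infty$, where $L_k=\infty$ is allowed. Let $v_k\in\cH_{L_k}$ satisfy
\[
\liminf\|v_k\|>0,\qquad \limsup\cN(v_k)\le0,\qquad \limsup\Omega(v_k)\le S_*.
\]
Then, along a subsequence, the $\cH_{L_k}$-distance from $v_k$ to the translates of some critical cluster tends to zero. In particular, $\cN(v_k)\to0$ and $\Omega(v_k)\to S_*$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LemComp} and Proposition \ref{PropCluster}(i)]
By \eqref{rel}, the $v_k$ are bounded in $L^2$ and uniformly Lipschitz. For each $\eta>0$, the set $\{|v_k|>\eta\}$ is therefore covered by boundedly many unit balls. A diagonal argument gives at most countably many non-zero profiles $v^j$, as in \eqref{lsc}, which capture all these sets. The nonlinear terms are cubic at zero, so their integrals converge to the sums over the profiles. Thus, along a subsequence,
\[
\sum_j\Omega(v^j)\le S_*,\qquad \gamma+\sum_j\cN(v^j)\le0,\qquad \gamma:=\lim\|v_k\|_*^2-\sum_j\|v^j\|_*^2\ge0 .
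\]
There is at least one profile, since otherwise $\gamma>0$ and the sums are empty. So some profile $u$ has $\cN(u)\le0$, and hence $\Omega(u)=S_*$. We must have $\cN(u)=0$, for otherwise $tu$ with $t$ slightly below one would contradict the definition of $S_*$. Every other profile has $\Omega(v^j)=0$, and therefore $\cN(v^j)=\|v^j\|_*^2$. It follows that there are no other profiles and that $\gamma=0$.

The function $u$ minimises $S_+$ on $\{\cN=0\}\setminus\{0\}$. As $D\cN(u)u<0$, the Lagrange multiplier vanishes, and $u=(1-\rho J)^{-1}JV'(u)\ge0$. Hence $u=JG(u)$.

Conversely, let $v$ be a non-zero critical point of $S$. Then $\inf v\ge G(\inf v)\ge\rho\inf v$, so $v\ge0$, $\cN(v)=0$ and $S(v)=\Omega(v)\ge S_*$. The minimisers are therefore exactly the critical clusters.

Since $u$ vanishes at infinity, $u\le\theta Ju+C\mathbf 1_{\{|\cdot|\le C\}}$. Iterating this bound gives exponential decay, and derivatives can be placed on $J$. Local convergence and $\gamma=0$ now give convergence in norm. Applying the argument to a minimising sequence in $\cH$ shows that critical clusters exist.

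Finally, the Hessian $Q(y)=\|y\|^2-\int\varrho_*y^2$ is non-negative on the tangent hyperplane of $\{\cN=0\}$, and $Q(u_*)<0$. So it has index one.
\end{proof}

\begin{lemma}\label{LemIter}
Fix $c,C,R>0$. There is $K$ such that the following holds for large $L$. Let $v_0\in\cH_L$ satisfy $\|v_0\|\le C$ and $S(v_0)\le S_*-c$, and put $v_{k+1}=JG(v_k)$.

If $\Omega(v_0)<S_*$, then $\|v_k\|_\infty\le\delta/4$ for some $k\le K$. If $\Omega(v_0)>S_*$, then $\int(v_k+\rho-1)_+\ge R+1$ for some $k\le K$.
\end{lemma}

\begin{proof}
By convexity of $W$, for $t\in[0,1]$,
\[
S\big(v_k+t(v_{k+1}-v_k)\big)\le S(v_k)-(t-t^2/2)\|v_{k+1}-v_k\|^2 .
\]
By \eqref{rel} and Lemma \ref{LemComp}, the set $\{S\le S_*-c\}$ does not meet $\{\Omega=S_*\}$. So $\Omega(v_k)-S_*$ keeps its sign. Until the stated event occurs, $\|v_k\|$ stays bounded away from zero and infinity, and $S(v_k)$ is bounded below. This follows from \eqref{rel} in the first case, and from \eqref{bounded} and \eqref{coer} in the second.

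It remains to bound $\|v-JG(v)\|$ from below for such functions $v$. Suppose that it tends to zero along a sequence. Then $\inf v\ge\rho\inf v-o(1)$, so the negative part of $v$ tends to zero uniformly. Hence $\cN(v)=\ip{v-JG(v)}v_\cH+o(1)\to0$ and $\Omega(v)\le S_*-c+o(1)$. This contradicts Lemma \ref{LemComp}.
\end{proof}

From now on we suppose Assumption \ref{Ass}. By uniqueness, we can centre $u_*$ so that it is even. We identify $\sA$ with the operator $y\mapsto J(\varrho_*y)$ on $\cH$.

\begin{lemma}\label{LemMode}
We have $0<\lambda<\infty$. There is an even function $\ell$, decaying exponentially with all its derivatives, such that $w=-\nabla\cdot(\varrho_*\nabla\ell)$ satisfies
\begin{equation}\label{eig}
Jw-w/\varrho_*=\lambda\ell,\qquad \ip\ell w=\int\varrho_*|\nabla\ell|^2=1 .
\end{equation}
\end{lemma}

\begin{proof}
Write $Q^\circ(m)=\int m^2/\varrho_*-\ip m{Jm}$ and $D=-\nabla\cdot\varrho_*\nabla$. The operators $\varrho_*^{1/2}J\varrho_*^{1/2}$ and $\sA$ have the same non-zero spectrum. So $Q^\circ$ is a non-negative form minus a form of rank one, and is weakly lower semicontinuous on $L^2$. It is negative at the even function $\varrho_*u_*$, and hence non-negative on odd functions. We may therefore restrict \eqref{lambda} to even $m$.

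Since $D(C_c^\infty)$ is dense in $L^2$, we have $\lambda>0$. Since $\ip m{Jm}\le C\|m\|_{-1}^2$, the supremum is finite and maximising sequences are bounded in $L^2$. A weak limit $w$ is a maximiser. Varying $w$ in the directions $D\varphi$ shows that $\ell:=(Jw-w/\varrho_*)/\lambda\in L^2$ solves $D\ell=w$. This gives \eqref{eig}, which can be rewritten as
\[
(\lambda-\Delta+\rho J\Delta)\ell=\nabla u_*\cdot\nabla\ell-J\nabla\cdot(m_*\nabla\ell).
\]
The symbol $\lambda+|k|^2(1-\rho\hat J)$ is elliptic and has no zeros in a complex strip. The coefficients on the right decay exponentially. Smoothness and decay of $\ell$ follow by iteration.
\end{proof}

Choose $c_0$ so that $u_*$, $\ell$ and their derivatives are $O(e^{-3c_0|\cdot|})$. Put $y_0=Jw$, $\sigma^2=\int\varrho_*\ell^2$ and
\[
p_0(y)=\int\varrho_*\ell\,y,\qquad p'(y)=\int\varrho_*\,y\,\nabla u_*,\qquad q(y)=\int\omega'(u_*)\,y .
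\]
From \eqref{eig} and the definition of $\omega$,
\begin{equation}\label{ids}
Q(y_0,\cdot)=-\lambda p_0,\qquad p_0(y_0)=1+\lambda\sigma^2,\qquad Q(u_*,\cdot)=-2q .
\end{equation}
The form $Q_1=Q+p'\cdot\sG^{-1}p'$ represents $1-\sA+\Pi$, so it is non-degenerate and has index one. The set $\{Q_1\le0\}\setminus\{0\}$ thus consists of two opposite cones. The even functions $u_*$ and $y_0$ lie in their interiors. We choose the sign of $\ell$ so that they lie in the same cone. Then $q$ and $p_0$ are strictly positive on this cone, and in particular $q(y_0)>0$.

For $z\in\T$, let $u_z,m_z,\ell_z$ be the periodised translates, and put $\varrho_z=\rho+m_z$. We use the same letters $Q,p_0,p',q$ for the corresponding objects on $\T$ centred at $z$. All identities above persist up to errors $O(e^{-cL})$. These are negligible even after multiplication by a power of $NL$, and we omit them.

\begin{lemma}\label{LemCoer}
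For large $L$ and all $y\in\cH_L$ with $q(y)\ge0$,
\begin{equation}\label{C1}
Q_1(y)+(p_0(y))_+^2/\sigma^2\ge c\|y\|^2 .
\end{equation}
Consequently, for all $y\in\cH_L$,
\begin{equation}\label{C2}
Q_1(y)+p_0(y)^2/\sigma^2\ge c\|y\|^2,\qquad Q_1(y)+Cq(y)^2\ge c\|y\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We first show that the left side of \eqref{C1} is positive for $y\in\cH\setminus\{0\}$. We may assume $Q_1(y)\le0$, and then $p_0(y)>0$. Write $y=ty_0+y'$ with $p_0(y')=0$, so that $t>0$ and $Q_1(y')\ge0$. By \eqref{ids}, the left side is at least $t^2(1+\lambda\sigma^2)/\sigma^2>0$.

Now take a sequence on growing tori with $\|y\|_*=1$. The left side of \eqref{C1} is $1-\int m_zy^2$ plus terms that converge under local convergence. By \eqref{lsc}, its limit is positive if the local limit of $y$ is non-zero. Otherwise the limit is $1$. This proves \eqref{C1}.

Applying \eqref{C1} to $y$ or $-y$ gives the first bound in \eqref{C2}. If $q(y)=0$, we can choose the sign so that $p_0\le0$. Hence $Q_1$ is coercive on $\ker q$, which gives the second bound.
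\end{proof}

\subsubsection{The Gaussian representation}

Let $\mathcal G$ be the law of the centred Gaussian field on $\T$ with covariance $(J(a-b)-L^{-d})/N$. Its samples have mean zero over $\T$. Consider the measure
\[
\mathbf M(dx,du)\propto\exp\Big(\sum_iu(x_i)\Big)\,dx\,\mathcal G(du).
\]
Its $x$-marginal is $\mu$. Given $x$, we have $u=u^x+\xi$, where $\xi$ has law $\mathcal G$. Given $u$, the particles are independent with density proportional to $e^u$. The $u$-marginal is
\[
\nu\propto e^{\Gamma}\mathcal G,\qquad \Gamma(u)=n\log\Av e^u.
\]

Let $\tilde E\in C^2(\R)$ equal $e^s$ for $s\le s_1$ and be quadratic beyond $s_1$. Put $\tilde\Gamma(u)=n\log\Av\tilde E(u)$. By Jensen's inequality $\Av\tilde E(u)\ge1$, and so $D^2\tilde\Gamma(u)[y,y]\le N\theta\|y\|_2^2$. The probability measure $\tilde\nu\propto e^{\tilde\Gamma}\mathcal G$ is therefore uniformly log-concave. We normalise $\mathbf M$, and with it $\mu$ and $\nu$, by requiring
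\[
\nu=e^{\Gamma-\tilde\Gamma}\tilde\nu.
\]

With overwhelming probability, $\|\xi\|_\infty<\eta_N$. Given $u$ with $\|u\|_\infty\le C$, Bernstein's inequality and a net on $\T$ show that, with overwhelming probability,
\begin{equation}\label{cond}
\big\|u^x-\big(\rho Je^u/\Av e^u-\rho\big)\big\|_\infty\le\eta_N .
\end{equation}

We call $v\in\cH_L$ an \emph{approximant} of $x$ if $\|v-u^x\|_\infty<2\eta_N$. We call $x$ \emph{$E$-low} if it has an approximant with $S(v)\le E$. If also $\fm(x)\le R$, this approximant has bounded norm, by \eqref{bounded} and \eqref{coer}.

\begin{lemma}\label{LemRough}
We have $\mu(A)=1+o(1)$ and $\mu(\cV)=1+o(1)$. For fixed $R>0$ and $E\in\R$,
\[
\mu\big(\fm(x)\le R,\ x\text{ is not $E$-low}\big)\le e^{-NE+o(N)} .
\]
In particular, $\mu(\fm\le R)\le e^{CN}$.
\end{lemma}

Near the critical clusters we need sharp estimates. Define
\begin{gather*}
Z_z=(Z_z^0,Z_z')=\sqrt N\,\big\langle(\ell_z,\nabla u_z),\ \varrho^x-\varrho_z\big\rangle\in\R^{1+d},\\
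U_z=\{\|u^x-u_z\|_\infty\le r\},\qquad U_z^*=\{\|u^x-u_z\|_\infty\le\eta_N^{1/2},\ \|\varrho^x-\varrho_z\|_z\le N^{-2/5}\}.
\end{gather*}
Let $c_N$, which is of order $e^{-NS_*}$, be defined by
\begin{equation}\label{cN}
k_N=L^dN^{d/2}\det\sG\,\sqrt{\lambda/2\pi}\;c_N .
\end{equation}

\begin{lemma}\label{LemSaddle}
For every small enough $r>0$ the following holds, uniformly in $z$.

(i) For $\phi\in C_c(\R^{1+d})$,
\[
\int_{U_z}\phi(Z_z)\,d\mu=c_N\Big(\int\phi(\zeta)e^{\lambda\zeta_0^2/2}d\zeta+o(1)\Big).
\]
The same is true with $U_z^*$ in place of $U_z$.

(ii) For $K,\eps>0$, either choice of sign, and large $N$,
\[
\mu\big(x\in U_z:\ |Z_z'|\le K,\ \pm Z_z^0\le K,\ \pm q(u^x-u_z)\ge\eps\big)\le e^{-N(S_*+c\eps^2)} .
\]
\end{lemma}

Both lemmas are proved in the appendix.

\subsubsection{Poincar\'e inequalities}

Put $g(x)=\mathcal G(\|u^x+\xi\|_\infty\le\delta)$, $\mu_\delta=g\mu$ and $A_\delta=\{\|u^x\|_\infty\le\delta/2\}$. On $A_\delta$ we have $1-g\le e^{-cN}$. Also $\mu_\delta$ has total mass $\tilde\nu(\|u\|_\infty\le\delta)$, which is $1-o(1)$ by Section \ref{SecRef}. Let $\bar f$ denote the mean of $f$ under $\mu_\delta$, normalised.

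Fix $c,C>0$ and a sequence $\eta_N'\to0$. Let $\cS_\pm$ be the set of $x$ for which some $v\in\cH_L$ satisfies
\[
\|v-u^x\|_\infty\le\eta_N',\qquad\|v\|\le C,\qquad S(v)\le S_*-c,\qquad\pm(\Omega(v)-S_*)>0.
\]

\begin{lemma}\label{LemPI}
For $f\in H^1(\mu)$ and large $N$,
\begin{align}
\int(f-\bar f)^2d\mu_\delta&\le C'L^2\int|\nabla f|^2d\mu_\delta,\label{PI0}\\
\int_{\cS_-}(f-\bar f)^2d\mu&\le C'L^2\cE(f),\label{PI-}\\
\int_{\cS_+}(f-1)^2d\mu&\le C'L^2\cE(f)\qquad\text{if }f=1\text{ on }B.\label{PI+}
\end{align}
\end{lemma}

\begin{proof}
If $\|u\|_\infty$ is bounded, the one-particle density is comparable to the uniform one. By tensorisation,
\begin{equation}\label{fibre}
\Var(f\mid u)\le CL^2\,\E\big[|\nabla f|^2\,\big|\,u\big].
\end{equation}
Let $F(u)=\E[f\mid u]$. Then $DF(u)y$ is the conditional covariance of $f$ and $\sum_iy(x_i)$, so $\|DF\|^2\le CN\Var(f\mid u)$. On the convex set $\{\|u\|_\infty\le\delta\}$ we have $\nu=\tilde\nu$. The Brascamp--Lieb inequality \eqref{BLineq} bounds the variance of $F$ on this set by $C\,\E\Var(f\mid u)$. Together with \eqref{fibre}, this proves \eqref{PI0}.

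Now consider the chain that draws $u_k$ given $x_k$, and then $x_{k+1}$ given $u_k$, from the conditional laws of $\mathbf M$. It preserves $\mu$. Start it at $x_0\in\cS_\pm$, with the corresponding function $v_0=v$. If $u$ is uniformly close to a function of bounded norm in $\cH_L$, then $\Av e^u=1+o(1)$. So by \eqref{cond}, for any bounded number of steps, $u^{x_k}$ is uniformly within $o(1)$ of the iterate $v_k$ with probability $1-o(1)$.

By Lemma \ref{LemIter}, with probability at least $1/2$ the chain reaches $A_\delta$ (from $\cS_-$) or $B$ (from $\cS_+$) within $K$ steps, and all the fields used on the way are bounded by a constant. Hence, for $x\in\cS_-$,
\[
(f(x)-\bar f)^2\le C\sum_{k\le K}\E_x\Big[(f(x_{k+1})-f(x_k))^2\mathbf 1_{\{\|u_k\|_\infty\le C\}}+(f(x_k)-\bar f)^2\mathbf 1_{A_\delta}(x_k)\Big].
\]
Integrate with respect to $\mu$. The first term gives $2\int_{\{\|u\|_\infty\le C\}}\Var(f\mid u)\,d\nu$, to which \eqref{fibre} applies. The second is controlled by \eqref{PI0}. This proves \eqref{PI-}. The proof of \eqref{PI+} is the same, without the second term.
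\end{proof}

\subsection{The proof of Theorem \ref{ThmI}}

Let $h(x)$ be the probability that the process started at $x$ hits $A$ before $B$. We use two standard facts \cite[Chapter 7]{BdH}. First, $\capa(A,B)=\cE(h)$ is the minimum of $\cE$ among functions equal to $1$ on $A$ and $0$ on $B$. Second, the mean hitting time of $B$ under the last-exit biased distribution is $\int h\,d\mu/\capa(A,B)$.

The following three propositions are proved in the next three sections.

\begin{proposition}\label{PropUp}
For $R\ge R_0$ there are Lipschitz functions $\chi$, equal to $0$ on $A$ and to $1$ near $B$, such that $\cE(\chi)\le(1+o(1))k_N$.
\end{proposition}

\begin{proposition}\label{PropLow}
If $0\le f\le1$, $f=1$ on $B$ and $\cE(f)\le Ck_N$, then
\[
\cE(f)\ge\big((1-\bar f)^2-o(1)\big)k_N.
\]
\end{proposition}

\begin{proposition}\label{PropMass}
$\int_{A^c}h\,d\mu=o(1)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThmI}]
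Since $h=1$ on $A$, we have $\bar h\to1$. Part (ii) follows from the three propositions, with $f=1-h$.

For part (i), the measures $\mu(\,\cdot\,|\,A)$ and $\mu(\,\cdot\,|\,\cV)$ are $o(1)$-close in total variation, so we may start from the former. Let $\tau'$ be the time spent in $A$ before $\tau_R$, and fix $t>0$. By the Feynman--Kac formula, $f(x)=\E_xe^{-tk_N\tau'}$ minimises
\[
\mathcal J(f)=\cE(f)+tk_N\int_Af^2d\mu
\]
among functions equal to $1$ on $B$. The competitor $(1+t\chi)/(1+t)$ gives
\[
\mathcal J(f)\le\Big(\frac t{1+t}+o(1)\Big)k_N.
\]
As $L^2k_N\to0$, \eqref{PI0} shows that $\int_A(f-\bar f)^2d\mu\to0$. Proposition \ref{PropLow} then gives
\[
\mathcal J(f)\ge\big((1-\bar f)^2+t\bar f^2-o(1)\big)k_N.
\]
These two bounds force $\bar f\to1/(1+t)$. Hence $k_N\tau'$ is asymptotically exponential with mean one.

By reversibility, for every $s\ge0$,
\[
\int_A\mathbb P_x\big(X(s)\notin A,\ s<\tau_R\big)\,\mu(dx)\le\int_{A^c}h\,d\mu=o(1).
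\]
So for each fixed $T$, the expected time spent outside $A$ before $\min(\tau_R,T/k_N)$ is $o(1/k_N)$. It follows that $k_N(\tau_R-\tau')\to0$ in probability.
\end{proof}

\subsection{Upper bound on the capacity}

\begin{proof}[Proof of Proposition \ref{PropUp}]\mbox{}
\step1{Coordinates near the critical clusters}
Since $u_z=Jm_z$, we have $Z_z'=\sqrt N\int\nabla m_z\,(u^x-u_z)$. For $x\in U_z$, the local masses of $\varrho^x$ are bounded. Using parity for the second estimate,
\begin{equation}\label{dz}
\partial_zZ_z'=\sqrt N\big(\sG+O(\|u^x-u_z\|_\infty)\big),\qquad|\partial_zZ_z^0|\le C\sqrt N\,\|\varrho^x-\varrho_z\|_z\le C'\sqrt N .
\end{equation}
Let $d_*(x)=\inf_z\|u^x-u_z\|_\infty$, and note that $\|u_z-u_{z'}\|_\infty\ge c\min(|z-z'|,1)$. For small $r$, the implicit function theorem gives $r'>0$ with the following property. If $d_*(x)<r'$, there is a unique $z(x)$ with $x\in U_{z(x)}$ and $Z'_{z(x)}=0$. Moreover,
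\[
\|u^x-u_{z(x)}\|_\infty\le Cd_*(x)\le r/2,\qquad |\nabla z(x)|\le CN^{-1/2}.
\]
Put $Z(x)=Z^0_{z(x)}(x)$. By \eqref{dz}, with $z=z(x)$,
\begin{equation}\label{gradZ}
|\nabla Z|^2=\ip{|\nabla\ell_z|^2}{\varrho^x}+O(\|\varrho^x-\varrho_z\|_z)=1+O(\|\varrho^x-\varrho_z\|_z).
\end{equation}

\step2{Choice of the test function}
Let $F$ be smooth and non-decreasing, with $F=0$ on $(-\infty,-K]$ and $F=1$ on $[K,\infty)$. Let $\vartheta$ be a $[0,1]$-valued Lipschitz function of $d_*$, equal to $1$ for $d_*\le r'/4$ and to $0$ for $d_*\ge r'/2$. For a small $\eps>0$ put
\[
\Omega_N(x)=\int\omega(u^x-4\eta_N),\qquad\zeta=\frac{\Omega_N-S_*}\eps,
\]
\[
\chi=\min\Big\{1,\ \max\big\{0,\ \zeta-1,\ \min\{\vartheta F(Z),\zeta+2\}\big\}\Big\}.
\]
Then $\chi=0$ for $\zeta\le-2$, $\chi=1$ for $\zeta\ge2$, and $\chi=\vartheta F(Z)$ for $|\zeta|\le1$.

We have $\Omega_N=0$ on $A$ and $\Omega_N\ge c\,\fm$ everywhere. So $\chi$ has the required boundary values once $R_0$ is large, and $\fm\le R_0$ on $\{|\zeta|\le2\}$. On that set, \eqref{bounded} and the bound $(\omega')^2\le C\omega$ give $|\nabla\Omega_N|^2\le C/N$. Hence $|\nabla\chi|\le C$.

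\step3{Negligible contributions}
By Lemma \ref{LemRough}, the configurations with $|\zeta|\le2$ that are not $(S_*+\eps^2)$-low contribute $o(k_N)$ to $\cE(\chi)$. Let $x$ be one of the others, with approximant $v$. Since $v$ has bounded norm and $\omega$ is cubic at zero, $\Omega(v)=\Omega_N(x)+o(1)$. By \eqref{rel}, $\cN(v)\le C\eps$.

Lemma \ref{LemComp} now shows that $v$ is as close as we wish to some $u_z$, provided $\eps$ is small and $N$ is large. In particular $\vartheta=1$ near $x$. Take $z=z(x)$ and $y=v-u_z$. Then $\|y\|$ is small, $p'(y)=o(1)$, and
\[
\tfrac12Q(y)\le\eps^2+O(\|y\|^3)+o(1),\qquad q(y)=\eps\zeta+O(\|y\|^2)+o(1).
\]
The second bound in \eqref{C2} gives $\|y\|\le C\eps$. Therefore $q(u^x-u_z)=\eps\zeta+O(\eps^2)$.

Replace $z(x)$ by the nearest point of an $N^{-1/2}$-net, which has $e^{o(N)}$ points. By \eqref{dz}, this changes $Z_z$ by $O(1)$. Lemma \ref{LemSaddle}(ii) shows that the remaining configurations in
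\[
\{\zeta\ge1,\ Z\le K\}\cup\{\zeta\le-1,\ Z\ge-K\}
\]
also contribute $o(k_N)$. For all other configurations, $|\nabla\chi|\le F'(Z)|\nabla Z|$.

\step4{The main contribution}
Let $\psi\in C_c(\R^d)$ be a probability density. If $d_*(x)<r'$, then \eqref{dz} gives
\[
N^{d/2}\det\sG\int\psi(Z_z'(x))\mathbf 1_{U_z}(x)\,dz=1+O(d_*(x))\ge\tfrac12 .
\]
Only points with $|z-z(x)|\le CN^{-1/2}$ contribute, and for them $|Z_z^0-Z|\le C$. If $x\in U_z^*$ for such a point, then $Z_z^0=Z+o(1)$, $d_*(x)=o(1)$ and, by \eqref{gradZ}, $|\nabla Z|^2=1+o(1)$.

Insert this identity into $\int F'(Z)^2|\nabla Z|^2d\mu$. By Lemma \ref{LemSaddle}(i), the sets $U_z\setminus U_z^*$ are negligible, and
\[
\cE(\chi)\le L^dN^{d/2}\det\sG\;c_N\Big(\int F'(s)^2e^{\lambda s^2/2}ds+o(1)\Big).
\]
The infimum of the last integral over $F$ and $K$ is $\sqrt{\lambda/2\pi}$. In view of \eqref{cN}, a diagonal choice of $F$ completes the proof.
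\end{proof}

\subsection{Lower bound on the capacity}

As in \cite{BEGK}, we retain the derivative of $f$ in one direction only. Here the direction is a displacement of all the particles.

\begin{proof}[Proof of Proposition \ref{PropLow}]
Let $T_t=T_t^z$ be the flow of $\nabla\ell_z$ on $\T$, acting on each particle, and let $|t|\le\eps$ for a small $\eps$. Define
\[
\Lambda_t(x)=H(T_tx)-H(x)+\sum_i\log\det DT_t(x_i),
\]
so that $\int\varphi(T_tx)e^{\Lambda_t(x)}\mu(dx)=\int\varphi\,d\mu$. Fix a probability density $\phi\in C_c(\R^{1+d})$ and put
\[
\alpha_z=N^{(d+1)/2}\det\sG\;\phi(Z_z)\mathbf 1_{U_z^*}.
\]

\step1{The weight along a flow line}
Let $\alpha_z(x)>0$. Write $\varrho_t=\varrho^{T_tx}$ and $m=\varrho_t-\varrho_z$. Then $\|m\|_z\le C(|t|+N^{-2/5})$. By \eqref{eig},
\begin{align*}
\frac d{dt}\ip{\ell_z}m&=\ip{|\nabla\ell_z|^2}{\varrho_t}=1+O(\|m\|_z),\\
\frac1N\frac d{dt}\Lambda_t&=\ip{\Delta\ell_z+\nabla\ell_z\cdot\nabla J\varrho_t}{\varrho_t}=\lambda\ip{\ell_z}m+\ip{\nabla\ell_z\cdot\nabla Jm}m .
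\end{align*}
The last term is $O(\|m\|_z^2)$. Hence
\[
\Lambda_t=\lambda\big(\sqrt N\,Z_z^0\,t+Nt^2/2\big)+O\big(N|t|^3+N^{3/5}t^2+N^{1/5}|t|\big).
\]
For small $\eps$ this gives $\Lambda_t\ge\lambda Nt^2/4-C$. Since $|\frac d{dt}T_tx|^2=N\ip{|\nabla\ell_z|^2}{\varrho_t}$, dominated convergence yields
\begin{equation}\label{resist}
\int_{-\eps}^\eps\Big|\frac d{dt}T_tx\Big|^2e^{-\Lambda_t}dt=(1+o(1))\sqrt{2\pi N/\lambda}\;e^{\lambda(Z_z^0)^2/2}.
\end{equation}

\step2{The values of $f$ at the endpoints}
Let $v_t=J((T_t)_\#\varrho_z-\rho)$. For $x\in U_z^*$ and $a\in\T$,
\[
u^{T_tx}(a)-v_t(a)=(u^x-u_z)(a)+\big\langle J(a-T_t\,\cdot)-J(a-\cdot),\ \varrho^x-\varrho_z\big\rangle=o(1),
\]
uniformly in $a$. In $\cH_L$ we have $v_t=u_z+ty_0+O(t^2)$. Since $Q(y_0)<0<q(y_0)$, it follows that $S(v_{\pm\eps})\le S_*-c\eps^2$ and $\pm(\Omega(v_{\pm\eps})-S_*)>0$. So $T_{\pm\eps}U_z^*\subset\cS_\pm$ for a suitable choice of the constants. By Step 1 and Lemma \ref{LemPI},
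\begin{equation}\label{ends}
\int\alpha_z\Big[(f(T_{-\eps}x)-\bar f)^2+(f(T_\eps x)-1)^2\Big]d\mu\le N^Ce^{-\lambda N\eps^2/4}L^2\cE(f)=o(c_N).
\end{equation}

\step3{The overlap of the flow lines}
We claim that for every configuration $x'$,
\begin{equation}\label{mult}
\int_\T\int_{-\eps}^\eps\alpha_z(T^z_{-t}x')\,dt\,dz\le1+C\eps .
\end{equation}
Suppose that the integrand is positive at $(t_0,z_0)$. Then both $\|u^{x'}-u_{z_0}\|_\infty$ and $\|\varrho^{x'}-\varrho_{z_0}\|_{z_0}$ are at most $C\eps$. So the integrand vanishes unless $|z-z_0|\le C\eps$.

On this convex range of $(t,z)$, consider the map $(t,z)\mapsto N^{-1/2}Z_z(T^z_{-t}x')$. By \eqref{eig} and parity, its derivative is $\operatorname{diag}(-1,\sG)+O(\eps)$. The map is therefore injective, and a change of variables gives \eqref{mult}.

\step4{Conclusion}
By \eqref{mult}, and by the Cauchy--Schwarz inequality along each flow line together with \eqref{resist},
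\begin{align*}
(1+C\eps)\cE(f)&\ge\int_\T dz\int\mu(dx)\,\alpha_z(x)\int_{-\eps}^\eps|\nabla f|^2(T_tx)\,e^{\Lambda_t(x)}dt\\
&\ge(1-o(1))\sqrt{\frac\lambda{2\pi N}}\int_\T dz\int\alpha_z\,e^{-\lambda(Z_z^0)^2/2}\big(f(T_\eps x)-f(T_{-\eps}x)\big)^2\mu(dx).
\end{align*}
By \eqref{ends}, Lemma \ref{LemSaddle}(i) and \eqref{cN}, the right side is $((1-\bar f)^2-o(1))k_N$. It remains to let $\eps\to0$.
\end{proof}

\subsection{The mass of the equilibrium potential}

\begin{proof}[Proof of Proposition \ref{PropMass}]
Fix a small $E>0$. Let $O$ be the set of $E$-low configurations outside $B\cup\cV$. By Lemma \ref{LemRough}, it suffices to show that $\int_Oh\,d\mu\to0$.

Let $v$ be an approximant of $x\in O$ with $S(v)\le E$. Since $x\notin\cV$, we have $\|v\|\ge c$. If $E$ is small, \eqref{rel} gives $\cN(v)<0$. Lemma \ref{LemComp} then excludes $\Omega(v)\le S_*$, because $S(v)$ is not close to $S_*$. Thus $O\subset\cS_+$.

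For $0<t\le1$, the function $h_t=\min(h/t,1)$ has the same boundary values as $h$. Hence
\[
\cE(h_t)=\cE(h,h_t)/t=\capa(A,B)/t\le2k_N/t.
\]
Applying \eqref{PI+} to $1-h_t$ gives $\mu(O\cap\{h\ge t\})\le CL^2k_N/t$. Since also $\mu(O)\le e^{CN}$,
\[
\int_Oh\,d\mu\le\int_0^1\min\big(e^{CN},\,CL^2k_N/t\big)\,dt\le CNL^2k_N\to0.\qedhere
\]
\end{proof}

\section{Deterministic initial conditions}\label{ChDet}

\begin{proof}[Proof of Theorem \ref{ThmII}]
Write $|m|=\sup_z\|m\|_z$, $m_t=\varrho^{X(t)}-\rho$, $\eta=(\log N)^{-2}$ and $T=1+n^2L^2$. Note that $T$ is polynomial in $N$, so $k_NT\to0$.

\step1{The gas stays homogeneous until time $T$}
Let $\varphi_s=\exp(s\Delta(1-\rho J))\varphi$, where $\varphi$ is a test function from the definition of $\|\cdot\|_z$. By It\^o's formula,
\begin{equation}\label{duhamel}
\ip\varphi{m_t}=\ip{\varphi_t}{m_0}+\int_0^t\ip{\nabla\varphi_{t-s}\cdot\nabla Jm_s}{m_s}\,ds+\frac{\sqrt2}N\sum_i\int_0^t\nabla\varphi_{t-s}(X_i)\cdot dB_i .
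\end{equation}
Let $[\varphi]_k$ be the sum of the $C^k$ norms of $\varphi$ over a covering by unit cubes. Then $|\ip\varphi m|\le C[\varphi]_d|m|$, and convolution with a finite measure is bounded for $[\,\cdot\,]_k$.

For $s\le1$, the semigroup is $e^{s\Delta}$ composed with convolution by a bounded measure. For $s\ge1$, the rescaled symbols $\exp(-|k|^2(1-\rho\hat J(k/\sqrt s)))$ form a bounded set of Schwartz functions. So the derivatives of order $j$ of the kernel have $L^1$ norm at most $C_js^{-j/2}$. Therefore
\[
[\varphi_s]_d\le C,\qquad[\nabla\varphi_s]_d\le Cs^{-1/2},\qquad[\nabla\varphi_s]_0\le C,\qquad[\nabla^2\varphi_s]_{2d}\le C/s\ \text{ for }s\ge1 .
\]
The quadratic term in \eqref{duhamel} satisfies $|\ip{\nabla\varphi\cdot\nabla Jm}m|\le C[\nabla\varphi]_d|m|^2$. By symmetrisation it also equals
\[
\frac12\iint(\nabla\varphi(a)-\nabla\varphi(b))\cdot\nabla J(a-b)\,m(da)\,m(db),
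\]
which is at most $C[\nabla^2\varphi]_{2d}|m|^2$ in absolute value. Its time integral is thus bounded by $C\log N\,\sup_{s\le t}|m_s|^2$.

Stop the process when $|m_t|$ reaches $C_1\eta$. Until then the local masses are bounded. For fixed $t\le T$ and $\varphi$, the stopped stochastic integral in \eqref{duhamel} has quadratic variation at most $C\log N/N$. So it exceeds $\eta$ in absolute value with probability at most $2\exp(-cN\eta^2/\log N)$.

The test functions are Lipschitz and decay exponentially. Up to an error $C\eta$ in $\ip\varphi{m_t}$, it therefore suffices to consider $CL^d\exp(C\eta^{-d})$ of them. We take a union bound over these functions and over a time grid of mesh $N^{-2}$. With probability $1-o(1)$, at all grid times before stopping,
\[
|m_t|\le C\eta+CC_1^2\eta^2\log N\le C_1\eta/2,
\]
provided $C_1$ is large. With probability $1-o(1)$, no particle moves by more than $N^{-1/2}$ between consecutive grid times. Hence the process is not stopped before $T$. In particular it stays in $A_\delta\subset\cV$.

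\step2{Equilibration in the vapour}
The function $g$ is smooth and positive. Let $X'$ be the diffusion with the additional drift $\nabla\log g$. It is reversible for $\mu_\delta$, and by \eqref{PI0} its spectral gap is at least $c/L^2$.

By the Cameron--Martin formula and the Cauchy--Schwarz inequality, each partial derivative of $g$ satisfies
\[
|\partial g|^2\le(1-g)N\|\partial u^x\|^2\le C(1-g)/N.
\]
So $|\nabla\log g|^2\le e^{-cN}$ on $A_\delta$. By Girsanov's theorem and Step 1, the laws of $X$ and $X'$ on $[0,T]$ are $o(1)$-close in total variation.

Consider the law of $X(1)$ restricted to paths that stay in $A_\delta$. The drift of each particle is then bounded. By Girsanov's theorem, this law has a density with respect to the uniform probability measure whose $L^2$ norm is at most $L^{Cn}$. On $A_\delta$ we have $0\le H\le Cn$ and $g\ge1/2$. Also $\mu(A_\delta)=1+o(1)$. So the density of $\mu_\delta$ is at least $e^{-Cn}$ on $A_\delta$, and the density of our law with respect to $\mu_\delta$ has $L^2(\mu_\delta)$ norm at most $L^{Cn}$.

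In the remaining time $T-1$, the spectral gap contracts this norm by $e^{-cn^2}$ on the complement of the constants. Thus the law of $X(T)$ is $o(1)$-close to $\mu_\delta$, and hence to $\mu(\,\cdot\,|\,\cV)$. The Markov property and Theorem \ref{ThmI} prove the first assertion.

For independent uniform particles, Bernstein's inequality and the net of Step 1 show that $|m_0|\le C\eta$ with probability $1-o(1)$. This bound is all that Step 1 requires.
\end{proof}

\appendix
\section{Appendix}

\subsection{Estimates for the reference measure}\label{SecRef}

We use two inequalities for a probability measure $P\propto e^{-U}$ on $\R^m$, where $U$ is uniformly convex with bounded Hessian.

The first is due to Bobkov and Ledoux \cite{BL}; see \cite[Proposition 1]{CE} for this formulation. For every absolutely continuous probability measure $P'$, the optimal transport cost from $P$ to $P'$, for the cost $U(b)-U(a)-\nabla U(a)\cdot(b-a)$, is at most the relative entropy of $P'$ with respect to $P$.

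The second is the Brascamp--Lieb inequality \cite{BrL}. If $\nabla^2U\ge\kappa$, then $\Var F\le\kappa^{-1}\E|\nabla F|^2$. This also holds for $P$ conditioned on a convex set.

For $y\in\cH_L$ of mean zero, put
\[
\tilde D(u,y)=\tfrac12\|y\|^2-\tfrac1N\big(\tilde\Gamma(u+y)-\tilde\Gamma(u)-D\tilde\Gamma(u)y\big)\ \ge\ \tfrac12(1-\theta)\|y\|^2 .
\]

\begin{lemma}\label{LemT}
Let $\Phi$ be measurable with values in $[-\infty,\infty)$, and let $\Psi$ be $\tilde\nu$-integrable. If $\Phi(u+y)-N\tilde D(u,y)\le\Psi(u)$ for all $u$ and $y$, then
\begin{equation}\label{T}
\log\int e^\Phi d\tilde\nu\le\int\Psi\,d\tilde\nu .
\end{equation}
Moreover, under $\tilde\nu$, possibly conditioned on $\{\|u\|_\infty\le\delta\}$,
\begin{equation}\label{BLineq}
\Var F\le\frac1{N(1-\theta)}\,\E\|DF\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By truncation we may assume that $\Phi$ is bounded. Condition on all but the first $m$ Fourier modes, and call the conditional law $P$. Apply the transport inequality with $P'\propto e^\Phi P$. Since $\log\int e^\Phi dP$ equals $\int\Phi\,dP'$ minus the relative entropy, this gives \eqref{T} for $P$. The Brascamp--Lieb inequality gives \eqref{BLineq} for $P$.

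Now take expectations and let $m\to\infty$. The tail $\sigma$-field of the Fourier modes is trivial under $\mathcal G$, and hence under $\tilde\nu$. Backward martingale convergence completes the proof.
\end{proof}

By translation invariance, $u$ and its derivatives are centred under $\tilde\nu$. Taking $\Phi$ linear in \eqref{T} shows that $\sqrt N\partial^\alpha u(a)$ is sub-Gaussian, uniformly in $N$, $L$ and $a$. By the Sobolev inequality on unit cubes,
\begin{equation}\label{supnorm}
\|u\|_\infty<\eta_N\quad\text{with overwhelming $\tilde\nu$-probability.}
\end{equation}
The same moment bounds show that $\sqrt Nu$ is tight for locally uniform convergence.

\begin{lemma}\label{LemCLT}
Under $\tilde\nu$, the field $\sqrt Nu$ converges locally uniformly in law to the centred Gaussian field $Y$ on $\R^d$ with covariance $J(1-\rho J)^{-1}$. Moreover, $N(\Av e^u-1)\to c_\rho/2$ in probability.
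\end{lemma}

\begin{proof}
Let $a\in C_c(\R^d)$, $a'=(1-\rho J)^{-1}a$, $J_0=J-L^{-d}$ and $F=\exp(it\sqrt N\ip au)$. Gaussian integration by parts gives
\[
\sqrt N\,\E[\ip{a'}uF]=\sqrt N\,\E\Big[\frac{\rho\ip{a'}{J_0\tilde E'(u)}}{\Av\tilde E(u)}F\Big]+it\ip{a'}{J_0a}\,\E F .
\]
Since $\tilde E'(u)=1+u+O(u^2)$ and $\Av\tilde E(u)=1+O(\Av u^2)$, the first term on the right is $\sqrt N\,\E[\ip{a'}{\rho Ju}F]+o(1)$. So
\[
\frac d{dt}\E F=-t\ip{a'}{Ja}\,\E F+o(1),
\]
which identifies the limit. In particular $N\,\E u(0)^2\to c_\rho$. By \eqref{BLineq}, $\Var(N\Av u^2)\le CL^{-d}$. The last assertion now follows from \eqref{supnorm} and $\Av u=0$.
\end{proof}

If $\|u\|_\infty\le\eta_N$, then $\Gamma$ and $\tilde\Gamma$ agree near $u$. The inequality $\log t\le t-1$ gives, for every $y$,
\begin{equation}\label{breg}
\Gamma(u+y)-\tilde\Gamma(u)-D\tilde\Gamma(u)y\le Ne^{\eta_N}\int W(y).
\end{equation}

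\begin{proof}[Proof of Lemma \ref{LemRough}]
If $x\in\cV$ and $\|\xi\|_\infty<\eta_N$, then $u\le s_1$, and there $\nu=\tilde\nu$. Hence $\mu(\cV)\le1+o(1)$. By \eqref{supnorm} and \eqref{cond}, $\mu(A)\ge1-o(1)$. Since $A\subset\cV$, the first assertion follows.

Let $\cS$ be the set of configurations in the second assertion. Let $\cS'$ be the open $\eta_N$-neighbourhood of $\{u^x:x\in\cS\}$ in the uniform norm. Then $\mu(\cS)\le2\nu(\cS')$. By \eqref{bounded}, on $\cS'$ we have
\[
\Gamma-\tilde\Gamma\le N\rho\int(e^u-\tilde E(u))\le CN.
\]
Apply \eqref{T} with $\Phi=\Gamma-\tilde\Gamma$ on $\cS'$ and $\Phi=-\infty$ elsewhere. For all $u$ and $y$,
\[
\Phi(u+y)-N\tilde D(u,y)\le N(C-c\|y\|^2).
\]
Suppose that $\|u\|_\infty<\eta_N$ and $u+y\in\cS'$. Then $y$ is an approximant of some $x\in\cS$, so $S(y)>E$ and $y\le C$. By \eqref{breg}, the same quantity is also at most $-N(E-C\eta_N\|y\|^2)$. The smaller of the two bounds is at most $-NE+o(N)$.

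We may therefore take $\Psi=-NE+o(N)$ on the event \eqref{supnorm} and $\Psi=CN$ elsewhere. This proves the second assertion. For the last one, take $E$ so negative that, by \eqref{coer}, no configuration with $\fm\le R$ is $E$-low.
\end{proof}

\subsection{Proof of Lemma \ref{LemSaddle}}

Write $u=u_z-M_*L^{-d}+y$, so that $y$ has mean zero. If $x\in U_z$ and $\|\xi\|_\infty\le r/2$, then $\|y\|_\infty\le2r$. The restriction on $\xi$ changes the integrals in the lemma only by a factor $1-o(1)$. We put
\[
e_z=e^{-c_0|\cdot-z|}+L^{-d},\qquad p=(p_0,p'),\qquad \Sigma=\operatorname{diag}(\sigma^2,\sG).
\]

\step1{Shifting the field}
On $\{\|y\|_\infty\le2r\}$, the Cameron--Martin formula gives $\nu(du)=e^{\mathcal R(y)}\tilde\nu(dy)$, where
\[
\mathcal R(y)=-N\!\int\! m_zy-\frac N2\Big(\|u_*\|^2-\frac{M_*^2}{L^d}\Big)-N\rho M_*+n\log\Big(1+\frac{\int m_ze^y}{\rho L^d\Av e^y}\Big).
\]
Note that $S_*=\frac12\|u_*\|^2-(1-\rho)M_*$. Using $\log(1+t)\le t$, $\Av e^y\ge1$ and $L^d\ge N$, we get
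\begin{equation}\label{Rup}
\mathcal R(y)\le-NS_*+N\int m_z(e^y-1-y)+C .
\end{equation}
Expanding the logarithm to second order and using Lemma \ref{LemCLT}, we get, in $\tilde\nu$-probability,
\begin{equation}\label{Rlim}
\mathcal R(y)=-NS_*+\frac N2\int m_zy^2-\frac{M_*c_\rho}2-\frac{(1-\rho)M_*^2}{2\rho}\frac N{L^d}+o(1).
\end{equation}

\step2{The conditional law of $Z_z$}
Given $u$, the mean of $\varrho^x$ is $\varrho_ze^y\big(1+O(L^{-d}+\Av y^2)\big)$. By independence of the particles, for $t\in\R^{1+d}$ with $|t|\le C|p(y)|$,
\[
\log\E\big[e^{\sqrt N\,t\cdot Z_z}\,\big|\,u\big]\le N\Big(t\cdot p(y)+\tfrac12t\cdot\Sigma t+Cr\int e_zy^2\Big)+C .
\]
Here we used $|p(y)|\le Cr$ and $|p(y)|^2\le C\int e_zy^2$. Take $t=-\Sigma^{-1}p(y)$. Chebyshev's inequality and \eqref{Rup} give
\begin{equation}\label{dom}
e^{\mathcal R(y)}\,\mathbf M\big(|Z_z|\le K\,\big|\,u\big)\le C_{K,r}\,e^{-NS_*+N\Phi(y)},
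\end{equation}
where
\[
\Phi(y)=\tfrac12\int m_zy^2-\tfrac12p(y)\cdot\Sigma^{-1}p(y)+Cr\int e_zy^2
\]
and $C$ does not depend on $r$. For the event $\{|Z_z'|\le K,\ Z_z^0\le K\}$, the same bound holds with the function $\Phi_+$ obtained by replacing $p_0$ by $(p_0)_+$.

\step3{Uniform integrability and part (ii)}
Let $y=y_1+y_2$, with $\|y\|_\infty\le2r$, $\|y_1\|_\infty\le\eta_N$ and $y_2\in\cH_L$. By \eqref{breg},
\[
\tilde D(y_1,y_2)\ge\tfrac12\|y_2\|_*^2-Cr\|y_2\|^2.
\]
For small $r$, Young's inequality and the first bound in \eqref{C2} give
\begin{equation}\label{young}
(1+r)\Phi(y_1+y_2)-\tilde D(y_1,y_2)\le-c\|y_2\|^2+C\int e_zy_1^2 .
\end{equation}
For arbitrary $y_1$, the left side is at most $C$. By \eqref{T} and \eqref{supnorm},
\begin{equation}\label{UI}
\log\int_{\{\|y\|_\infty\le2r\}}e^{(1+r)N\Phi}d\tilde\nu\le CN\,\E\int e_zy_1^2+o(1)\le C .
\end{equation}

For part (ii), restrict to $\|\xi\|_\infty<\eta_N$. For the upper sign we then have $q(y)\ge\eps-o(1)$, and so $q(y_2)\ge\eps/2$. By \eqref{C1}, the bound \eqref{young} holds for $\Phi_+$, with or without the factor $1+r$, and its right side is at most $-c\eps^2$. Part (ii) follows from \eqref{T} and \eqref{dom}. The lower sign is treated in the same way, applying \eqref{C1} to $-y_2$.

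\step4{The limit}
For $y$ in a set of $\tilde\nu$-probability $1-o(1)$, the following hold given $u$.
\begin{itemize}
\item By the central limit theorem, $Z_z$ is asymptotically Gaussian with mean $p(\sqrt Ny)$ and covariance $\Sigma$. The off-diagonal blocks of the covariance vanish by parity.
\item With conditional probability $1-o(1)$, we have $x\in U_z^*$ and $\|\xi\|_\infty\le r/2$. The uniform bounds come from \eqref{cond}. The conditional mean of $\varrho^x$ is within $O_P(N^{-1/2})$ of $\varrho_z$ in the norm $\|\cdot\|_z$. The fluctuation about this mean has expected norm $O(N^{-1/2})$, because $H^d$ embeds in the continuous functions on a unit cube.
\end{itemize}
By \eqref{dom} and \eqref{UI} we may pass to the limit under the integral. Let $\gamma_\Sigma$ be the centred Gaussian density with covariance $\Sigma$. For $U_z$ and $U_z^*$ alike, the integral in part (i), divided by the exponential of the deterministic terms in \eqref{Rlim}, converges to
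\[
\int\phi(\zeta)\;\E\Big[e^{\frac12\int m_*Y^2}\gamma_\Sigma(\zeta-p(Y))\Big]d\zeta .
\]

It remains to evaluate this Gaussian integral. Let $b=J(\varrho_*\ell)$, so that $p_0=\ip b\cdot_\cH$. The field $Y$ has precision operator $1-\rho J$ on $\cH$. The tilt changes this into
\[
P=1-\sA+\Pi+\sigma^{-2}b\otimes b,
\]
which is positive by \eqref{C2}. By \eqref{ids}, $(1-\sA+\Pi)^{-1}b=-y_0/\lambda$. The determinant formula for a rank-one perturbation gives
\[
\det\big[P(1-\rho J)^{-1}\big]=\Big(1-\frac{1+\lambda\sigma^2}{\lambda\sigma^2}\Big)\det\big[(1-\sA+\Pi)(1-\rho J)^{-1}\big]=\frac{e^{-M_*c_\rho}\mathcal D}{\lambda\sigma^2}.
\]
The function $Q(y)+(\zeta-p(y))\cdot\Sigma^{-1}(\zeta-p(y))$ is minimal at $\zeta_0y_0$ plus an element of $\ker(1-\sA)$, and its minimum is $-\lambda\zeta_0^2$. The expectation above therefore equals
\[
(2\pi)^{-(d+1)/2}\Big(\frac{\lambda\,e^{M_*c_\rho}}{\mathcal D\det\sG}\Big)^{1/2}e^{\lambda\zeta_0^2/2}.
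\]
Together with \eqref{Rlim}, \eqref{rate} and \eqref{cN}, this proves part (i).\qed

\subsection{Proof of Proposition \ref{PropCluster}(ii)}

In this section $\kappa=\log(1/\rho)$, limits are taken as $\rho\to0$, and constants do not depend on $\rho$. Let $u$ be a critical cluster, translated so that its maximum is at the origin. Put $\varphi=J/J(0)$. A related concentration phenomenon for nonlocal eigenvalue problems is studied in \cite{HM}.

\step1{The shape of the cluster}
From $u(0)\le G(u(0))$ we get $u(0)\ge\kappa$. For fixed $\eps>0$ and small $\rho$, we have $S(t\varphi)<0$ whenever $t\ge(1+\eps)\kappa$. Hence
\[
S_*\le\max_tS(t\varphi)\le(1+o(1))\frac{\kappa^2}{2J(0)}.
\]
For $s\ge0$ we have $W(s)\le\eps sG(s)+C_\eps\rho s^2$. Since $\int uG(u)=\|u\|^2$, this gives $\int W(u)=o(\|u\|^2)$. Thus $\|u\|^2\le(1+o(1))\kappa^2/J(0)$. On the other hand,
\[
\|u-u(0)\varphi\|^2=\|u\|^2-u(0)^2/J(0).
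\]
It follows that $u/\kappa\to\varphi$ in $\cH$, and hence in $C^2$.

Let $u'$ be a second critical cluster centred in the same way, possibly equal to $u$. Put $u_s=(1-s)u+su'$ for $s\in[0,1]$. Because $J$ is positive definite and integrable, it has a unique and non-degenerate maximum at the origin. As $\nabla u_s(0)=0$, we obtain
\[
-C\kappa|a|^2\le u_s(a)-u_s(0)\le-c\kappa\min(|a|^2,1).
\]
So $\int_{\{|a|\le1\}}\rho e^{u_s}$ is of order $\beta_s=\rho e^{u_s(0)}\kappa^{-d/2}$. The equation $u(0)=\int JG(u)$ shows that $\beta_0$ is of order $\kappa$. The same holds for $\beta_1$, and hence for every $\beta_s$.

If $y(0)=0$ and $\nabla y(0)=0$, then $|y(a)|\le C|a|^2\|y\|$. Consequently
\begin{equation}\label{dilute}
\int\rho e^{u_s}\varphi^2\ge c\kappa,\qquad\int\rho e^{u_s}y^2\le\frac C\kappa\|y\|^2\quad\text{if }y(0)=0,\ \nabla y(0)=0 .
\end{equation}

\step2{Non-degeneracy}
The second bound in \eqref{dilute} holds on a subspace of codimension $d+1$. So for small $\rho$, the operator $\sA$ has at most $d+1$ eigenvalues in $[1,\infty)$. One of them exceeds $1$, and the translations account for the other $d$.

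\step3{Uniqueness}
The difference $y=u'-u$ satisfies $y=J(\gamma y)$, where $\gamma=\int_0^1\rho e^{u_s}ds$. Write $y=t\varphi+y'$ with $t=y(0)$. Then $y'(0)=0$, $\nabla y'(0)=0$ and $\ip\varphi{y'}_\cH=0$. Testing the equation against $t\varphi-y'$ gives
\[
t^2\Big(\int\gamma\varphi^2-\|\varphi\|^2\Big)+\Big(\|y'\|^2-\int\gamma y'^2\Big)=0 .
\]
By \eqref{dilute}, this forces $t=0$ and $y'=0$ when $\rho$ is small.\qed

\end{document}
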